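\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\edim}{edim}
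\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title{Klt Singularities in Large Characteristic and Uniform Positivity of $F$-Signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a klt singularity of characteristic $p$ is strongly $F$-regular once $p$ exceeds a number depending only on its dimension, a lower bound for its normalized volume, and an upper bound for its multiplicity or embedding dimension. Its $F$-signature is then bounded below in terms of the same data. For complete intersections the dimension and the volume suffice. The singularity is not assumed to lift to characteristic $0$ or to admit a resolution. Consequently, a sequence of klt singularities of fixed dimension with $p\to\infty$ has uniformly positive $F$-signature if and only if it has bounded multiplicity and uniformly positive normalized volume.
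\end{abstract}

\maketitle

\section{Introduction}

All ground fields in this article are algebraically closed. A \emph{klt germ} $(X,\Delta,o)$ consists of a normal variety $X$ of dimension $d\geq 2$, an effective $\QQ$-divisor $\Delta$ with $K_X+\Delta$ $\QQ$-Cartier, and a closed point $o$ near which every divisor over $X$ has positive log discrepancy. We write $(R,\fm,k)$ for the completion of $\cO_{X,o}$, $e(R)$ for its multiplicity, and $\nvol(o,X,\Delta)$ for the normalized volume of \cite{Li18}.

\subsection{Klt singularities and strong $F$-regularity}

A strongly $F$-regular pair is klt \cite{HW02}. The converse holds for the reductions modulo $p\gg0$ of one fixed complex klt singularity \cite{Hara98,MS97,Takagi04}. Luo and Polstra \cite{LP26}, and independently Ajit and Apsley \cite{AA26}, recently proved that the $F$-signatures of these reductions stay away from $0$, as was asked in \cite{CRST18}. In these theorems the meaning of ``$p\gg0$'' depends on the chosen complex singularity. They therefore say nothing about a klt singularity that is given in characteristic $p$.

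For such singularities, the known results concern low dimensions. Klt surfaces are strongly $F$-regular when $p>5$ \cite{Hara98b}. Klt threefolds are Cohen-Macaulay when $p$ is large \cite{HW19}, and those which are not weakly exceptional are $F$-regular when $p>5$ \cite{LiuPande}; see \cite{Jiang26} for recent global results on threefolds. On the other hand, in every characteristic there are klt threefolds that are not $F$-pure \cite{CTW18}. Thus no bound on $p$ in terms of the dimension alone is possible. Our main result is a bound in terms of numerical invariants, valid in every dimension.

\begin{maintheorem}\label{main: F-regular}
Fix integers $d\geq 2$ and $N\geq 1$ and a real number $\varepsilon>0$. There exist $p_0$ and $c>0$ with the following property. Let $(X,\Delta,o)$ be a klt germ of dimension $d$ and characteristic $p\geq p_0$ such that
\[
\nvol(o,X,\Delta)\geq\varepsilon\qquad\text{and}\qquad \min\{e(R),\edim(R)\}\leq N.
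\]
Then $R$ is strongly $F$-regular and $s(R)\geq c$. More generally, if $0\leq\Delta'\leq\Delta$ is a $\QQ$-divisor whose nonzero coefficients are at least $\varepsilon$, then $(R,\Delta')$ is strongly $F$-regular and $s(R,\Delta')\geq c$.

If $R$ is a complete intersection, the hypothesis involving $N$ may be omitted, and $p_0$ and $c$ depend only on $d$ and $\varepsilon$.
\end{maintheorem}

These germs do not form a bounded family, so the theorem does not follow by spreading out. Their equations may have any degree, and the Cartier index of $K_X+\Delta$ is arbitrary and may be divisible by $p$. We do not assume that $R$ is Cohen-Macaulay, that it lifts to characteristic $0$, or that it has a resolution of singularities.

\begin{remark}
The bounds on the volume and on the coefficients cannot be removed; see Examples~\ref{ex: volume} and~\ref{ex: coefficients}. In characteristic $0$ a lower bound on the volume implies an upper bound on the multiplicity \cite{XZ24}. We have not proved this in large characteristic, except for complete intersections. Our proof is by compactness and gives no explicit value for $p_0$ or $c$.
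\end{remark}

\subsection{Uniform positivity of $F$-signature}

The volume and multiplicity hypotheses of Main Theorem~\ref{main: F-regular} are both forced by its conclusion. We obtain a numerical characterization of uniform positivity for arbitrary sequences of singularities.

\begin{maintheorem}\label{main: characterization}
Let $(X_i,\Delta_i,o_i)$ be klt germs of dimension $d$ and characteristics $p_i\to\infty$. Assume that the nonzero coefficients of the $\Delta_i$ are bounded away from $0$. Then $\liminf s(R_i,\Delta_i)>0$ if and only if
\[
\limsup e(R_i)<\infty\qquad\text{and}\qquad\liminf\nvol(o_i,X_i,\Delta_i)>0.
\]
\end{maintheorem}

\subsection{Depth, ideal containments, and thresholds}

Properties that are controlled by the $F$-signature now pass to klt singularities of large characteristic.

\begin{maintheorem}\label{main: consequences}
Let $(X,\Delta,o)$, $p_0$, and $c$ be as in Main Theorem~\ref{main: F-regular}.
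\begin{enumerate}
\item The ring $R$ is Cohen-Macaulay. The \'etale fundamental group of its punctured spectrum and the torsion subgroup of its class group have order at most $1/c$.
\item For every ideal $I\subseteq R$ and every $n\geq1$, $I^{(d\lceil d/c\rceil n)}\subseteq I^n$.
\item Assume that the nonzero coefficients of $\Delta$ are at least $\varepsilon$, and let $\eta>0$. If $p\geq p_1(d,N,\varepsilon,\eta)$, then every nonzero $f$ in the maximal ideal of $\cO_{X,o}$ satisfies
\[
\lct_{(X,\Delta)}(f)-\eta\leq\fpt_{(R,\Delta)}(f)\leq\lct_{(X,\Delta)}(f).
\]
\end{enumerate}
\end{maintheorem}

\subsection{Methods and relation to earlier work}

We replace $R$ by a birational hypersurface whose discriminant has bounded order, together with ideals that approximate its log discrepancies. These data have a limit in characteristic $0$ as $p\to\infty$. The volume hypothesis forces the limit to be klt in a suitable sense. A resolution of the limit need not descend to characteristic $p$, but one divisorial valuation does, and initial forms along that valuation suffice to construct Frobenius splittings.

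Several ingredients come from elsewhere. Limits of this kind were used for log canonical thresholds in \cite{dFM09,dFEM11} and for $F$-pure thresholds in \cite{Sato21}. Lemma~\ref{lem: approximation} is a valuative form of the theorem of Hochster and Huneke that discriminants are test elements \cite[Section~6]{HH90}. Theorem~\ref{thm: limit is klt} uses a case of Musta\c{t}\u{a}'s summation formula \cite{Mustata02}; bounding thresholds by the volume is in the spirit of \cite{Zhuang24}. The splittings come from Hara's surjectivity theorem. The differential operators in Lemma~\ref{lem: signature} are those of \cite[Lemma~3.1 and Corollary~3.2]{LP26}, and related operators appear in \cite{AA26}. Theorem~\ref{thm: multiplicity} extends to klt singularities a bound of Huneke and Watanabe for $F$-rational rings \cite{HuW15}.

\section{Preliminaries}

\subsection{Log discrepancies and normalized volume}

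Let $(X,\Delta,o)$ be a klt germ of characteristic $p>0$, and let $L$ be the fraction field of $R$. Since $[L:L^p]=p^d$, the space $\Omega^d_L$ has dimension one, and a nonzero $\omega\in\Omega^d_L$ defines a canonical divisor $\Div(\omega)$ on $\Spec(R)$.

A \emph{divisorial valuation centered on $\fm$} is a valuation $\nu$ of $L$ with value group $\ZZ$ that dominates $R$ and whose residue field $\kappa$ has transcendence degree $d-1$ over $k$. By restriction, these correspond to the divisors over $X$ with center $o$. Identify the completion of $L$ at $\nu$ with $\kappa((t))$. A uniformizer together with lifts of a $p$-basis of $\kappa$ is a $p$-basis of both $L$ and $\kappa((t))$. Forms can therefore be expanded as
\begin{equation}\label{eq: expansion}
\omega=\sum_{j\geq a}t^j\,\frac{dt}{t}\wedge\theta_j,\qquad \theta_j\in\Omega^{d-1}_\kappa,\quad\theta_a\neq0.
\end{equation}
We put $a_\nu(\omega)=a$. If $l(\Div(\omega)+\Delta)=\Div(h)$, then the log discrepancy of $\nu$ is
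\begin{equation}\label{eq: discrepancy}
A_{(X,\Delta)}(\nu)=a_\nu(\omega)-\nu(h)/l.
\end{equation}

The volume of $\nu$ is $\vol(\nu)=\lim_j d!\,\ell(R/\{\nu\geq j\})/j^d$. The normalized volume $\nvol(o,X,\Delta)$ is the infimum of $A_{(X,\Delta)}(\nu)^d\vol(\nu)$ over all divisorial valuations centered on $\fm$. If $\fc$ is $\fm$-primary, then $\fc^j\subseteq\{\nu\geq j\nu(\fc)\}$ for all $j$, and hence
\begin{equation}\label{eq: volume}
A_{(X,\Delta)}(\nu)^d\,e(\fc)\geq\nvol(o,X,\Delta)\,\nu(\fc)^d.
\end{equation}

\subsection{The Cartier operator and $F$-signature}

We always write $q=p^e$. Let $C^e$ be the iterated Cartier operator on top forms. For a form expanded as in \eqref{eq: expansion},
\begin{equation}\label{eq: Cartier}
C^e(\omega)=\sum_j t^j\,\frac{dt}{t}\wedge C^e(\theta_{qj}).
\end{equation}
Define $\Phi^e_\omega(f)=C^e(f\omega)/\omega$. If $a=a_\nu(\omega)$, then \eqref{eq: Cartier} and the surjectivity of $C^e$ on $\Omega^{d-1}_\kappa$ give
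\begin{equation}\label{eq: image}
\Phi^e_\omega\big(\{\nu\geq j\}\big)=\big\{\nu\geq\lceil (j+a)/q\rceil-a\big\}.
\end{equation}

Every $p^{-e}$-linear map $L\to L$ has the form $f\mapsto\Phi^e_\omega(uf)$ with $u\in L$. For an effective $\QQ$-divisor $\Delta'$, this map sends $R(\lceil(q-1)\Delta'\rceil)$ into $R$ if and only if
\begin{equation}\label{eq: maps}
\Div(u)\geq(q-1)\Div(\omega)+\lceil(q-1)\Delta'\rceil.
\end{equation}
The splitting ideal $I_e^{\Delta'}$ consists of the elements of $R$ that all such maps send into $\fm$. By \cite{BST12}, the limit $s(R,\Delta')=\lim_e\ell(R/I_e^{\Delta'})/q^d$ exists, and it is positive exactly when $(R,\Delta')$ is strongly $F$-regular.

\subsection{Reduction to prime characteristic}

Suppose that finitely many objects over a field of characteristic $0$ are defined over a finitely generated $\ZZ$-subalgebra $T$. A statement holds for \emph{general reductions} if, after inverting a nonzero element of $T$, it holds after base change along every homomorphism from $T$ to an algebraically closed field of positive characteristic.

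\begin{theorem}[{\cite[Sections~3 and~4]{Hara98}, \cite{MS97}}]\label{thm: Hara}
Let $E$ be a smooth projective variety of characteristic $0$, and let $D$ be an ample $\QQ$-divisor whose fractional part has simple normal crossing support. For general reductions and all $e\geq1$, the map
\[
C^e:H^0(E,\omega_E(\lceil qD\rceil))\to H^0(E,\omega_E(\lceil D\rceil))
\]
is surjective.
\end{theorem}

This is usually stated at closed points of $\Spec(T)$. The proof needs only $p>\dim E$, a lifting to $W_2$, and Serre vanishing. It therefore applies to all general reductions in the sense above, once $T$ is smooth over $\ZZ$.

\begin{lemma}\label{lem: Hara}
Let $E$ be a smooth projective variety of characteristic $0$, $\theta$ a nonzero rational top form, $D$ an ample $\QQ$-divisor, and $\Sigma$ an effective divisor. Assume that $-D-\Div(\theta)$ has simple normal crossing support and coefficients less than $1$. For general reductions and all $q\gg0$, there is a rational top form $\psi$ with $\Div(\psi)+qD\geq\Sigma$ and $C^e(\psi)=\theta$.
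\end{lemma}

\begin{proof}
Let $\mu:E'\to E$ be a log resolution of the union of the supports of $D$, $\Div(\theta)$, and $\Sigma$. By hypothesis, $\Div_{E'}(\theta)+\mu^*D$ has coefficients greater than $-1$. Choose a small $\QQ$-divisor $G$, with positive coefficients on precisely the components of the resulting normal crossing divisor, so that $D'=\mu^*D-G$ is ample and $\Div_{E'}(\theta)+D'$ still has coefficients greater than $-1$. Then $\theta\in H^0(E',\omega_{E'}(\lceil D'\rceil))$. Theorem~\ref{thm: Hara} gives $\psi$ with $C^e(\psi)=\theta$ and $\Div_{E'}(\psi)+\lceil qD'\rceil\geq0$. On $E$ this implies $\Div(\psi)+qD\geq q\mu_*G-\Supp(\mu_*G)$, and the right side is at least $\Sigma$ for $q\gg0$.
\end{proof}

\section{Multiplicity, Discriminants, and Anticanonical Ideals}\label{sec: char p}

In this section $(X,\Delta,o)$ is a klt germ of characteristic $p>0$. Let $x_1,\ldots,x_d$ generate a minimal reduction of $\fm$. Put $A=k[[x_1,\ldots,x_d]]$, with maximal ideal $\fm_A$ and fraction field $K$, and let $r=e(R)=[L:K]$. Let $V$ be the valuation ring of $\ord=\ord_{\fm_A}$, and let $W$ be the integral closure of $V$ in $L$. Then $x_1$ is a uniformizer of $V$, the $V$-module $W$ is free of rank $r$, and $\fm\subseteq x_1W$. The maximal ideals of $W$ define divisorial valuations centered on $\fm$.

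\begin{lemma}\label{lem: Skoda}
We have $x_1^{d-1}W\subseteq VR$.
\end{lemma}

\begin{proof}
Choose $\omega$ with $\Div(\omega)\geq0$, and write $l(\Div(\omega)+\Delta)=\Div(h)$. Choose $0\neq w\in W$ with $wW\subseteq VR$. By \eqref{eq: maps}, the map $\varphi(f)=\Phi^e_\omega(h^{\lceil q/l\rceil}f)$ sends $R$ into $R$. Let $\nu$ be the valuation of a maximal ideal of $W$, and put $a=a_\nu(\omega)$. As $q\to\infty$,
\[
\frac{\nu(w)+\lceil q/l\rceil\nu(h)+a}{q}\longrightarrow\frac{\nu(h)}{l},
\]
and the limit is less than $a$ because the germ is klt. By \eqref{eq: image}, for $q\gg0$ the $W$-module $\varphi(wW)$ contains $W$ after localizing at each maximal ideal. Thus $W\subseteq\varphi(VR)$.

The ring $V$ is spanned over $V^q$ by the monomials in $x_1,x_2/x_1,\ldots,x_d/x_1$ with exponents less than $q$. All of these lie in $x_1^{-(d-1)q}A$. Hence $\varphi(VR)\subseteq x_1^{1-d}V\varphi(R)\subseteq x_1^{1-d}VR$.
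\end{proof}

\begin{theorem}\label{thm: multiplicity}
A klt germ of any characteristic $p>0$ satisfies
\[
e(R)\leq\binom{\edim(R)-1}{d-1}.
\]
If $R$ is a complete intersection, then $e(R)$ is bounded in terms of $d$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem: Skoda}, the $V$-module $VR/x_1^dW$ contains $x_1^{d-1}W/x_1^dW\cong(V/x_1V)^r$. Since $V$ is a discrete valuation ring, $VR/x_1^dW$ needs at least $r$ generators. It is a quotient of $V\otimes_AR/\fm^d$. The $x_j$ are part of a minimal generating set of $\fm$, so
\[
r\leq\ell\big(R/(\fm^d+\fm_AR)\big)\leq\binom{\edim(R)-1}{d-1}.
\]
For a complete intersection of embedding dimension $d+n$ this gives $2^n\leq e(R)\leq\binom{d+n-1}{d-1}$, which bounds $n$ in terms of $d$.
\end{proof}

For the rest of this section, assume that $r<p$, and fix $0\leq\Delta'\leq\Delta$ whose nonzero coefficients are at least $\varepsilon$. Then $L/K$ is separable, and $W$ is tamely ramified over $V$. Put $dx=dx_1\wedge\cdots\wedge dx_d$, and abbreviate $a_\nu=a_\nu(dx)$ and $\Phi^e=\Phi^e_{dx}$. The divisor $\Theta=\Div(dx)+\Delta$ is effective and $\QQ$-Cartier. We write $l\Theta=\Div(h)$.

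\begin{proposition}\label{prop: presentation}
There exist $z\in\fm$ and $0\neq\gamma\in\fm_A$ with the following properties.
\begin{enumerate}
\item $L=K(z)$, and the discriminant of the minimal polynomial $P$ of $z$ divides $\gamma$.
\item The subring $B=A[z]\cong A[Z]/(P)$ contains $\gamma R$, and $\Div(\gamma)\geq\Div(dx)+\Supp(\Delta')$.
\item $\ord(\gamma)\leq 1+dr^2+dr/\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Extend $\ord$ to an algebraic closure of $K$, and let $\sigma\neq\sigma'$ be two $K$-embeddings of $L$. Over the strict henselization $V'$ of $V$, the ring $W$ becomes a product of rings $V'[x_1^{1/n}]$ with $p\nmid n$. The two embeddings differ on an idempotent or on one of the elements $x_1^{1/n}$. So some $w\in W$ has $\ord(\sigma w-\sigma'w)\leq1$. By Lemma~\ref{lem: Skoda}, any set of generators of the $A$-module $R$ contains an element $g$ with $\ord(\sigma g-\sigma'g)\leq d$. A general $k$-linear combination $z$ of the generators satisfies this inequality for all pairs $\sigma\neq\sigma'$ at once. After subtracting a constant, $z\in\fm$. Then $L=K(z)$ and $\ord(\disc P)\leq dr^2$.

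Next, we have
\[
dx=x_1^d\,\frac{dx_1}{x_1}\wedge d(x_2/x_1)\wedge\cdots\wedge d(x_d/x_1).
\]
By tameness, $a_\nu=d\,\nu(x_1)$ for each valuation $\nu$ of $L$ lying over $V$. So \eqref{eq: discrepancy} gives $\ord(\sigma h)<ld$ for every embedding $\sigma$, and the norm of $h$ has order less than $ldr$. A prime divisor of $\Spec(A)$ lying under a component of $\Delta'$ occurs in the divisor of this norm with coefficient at least $l\varepsilon$. The product $b$ of the equations of these prime divisors therefore has order at most $dr/\varepsilon$.

Put $\gamma=x_1b\disc(P)$. The element $P'(z)$ divides $\disc(P)$ in $B$, and it lies in the conductor of $B\subseteq R$ and in the different $R(-\Div(dx))$. This proves (2).
\end{proof}

For $m\geq1$, define the ideal
\[
\fb_m=B\cap R\big({-m}\Div(dx)-\lceil m\Delta'\rceil\big)
\]
of $B$. Then $\fb_m\fb_{m'}\subseteq\fb_{m+m'}$, $\fb_{m+1}\subseteq\fb_m$, and $\gamma^m\in\fb_m$. By \eqref{eq: maps}, the elements of $\fb_{q-1}$ define $p^{-e}$-linear maps for the pair $(R,\Delta')$. These ideals also approximate log discrepancies, with an error that does not depend on $l$.

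\begin{lemma}\label{lem: approximation}
For every divisorial valuation $\nu$ centered on $\fm$ and every $m\geq1$,
\[
\nu(\fb_m)\leq m\,\nu(h)/l+3\nu(\gamma).
\]
\end{lemma}

\begin{proof}
Let $f=h^{\lceil mq/l\rceil}$, which lies in $R(-q\lfloor m\Theta\rfloor)$. Since $x_1,\ldots,x_d$ is a $p$-basis of $L$, we can write $f=\sum_\alpha f_\alpha^qx^\alpha$ with $0\leq\alpha_j<q$. Some $\alpha$ satisfies $\nu(f_\alpha)\leq\nu(f)/q$. We have
\[
\gamma f_\alpha=\Phi^e\Big(\gamma^q\prod\nolimits_jx_j^{q-1-\alpha_j}\cdot f\Big).
\]
By \eqref{eq: maps}, the right side is the value at $f$ of a $p^{-e}$-linear map from $R$ to $R$. Localizing at height one primes shows that $\gamma f_\alpha\in R(-\lfloor m\Theta\rfloor)$. One more factor of $\gamma$ compensates for the rounding of $m\Delta'$, and another moves the element into $B$. Thus $\gamma^3f_\alpha\in\fb_m$. Let $q\to\infty$.
\end{proof}

\begin{proposition}\label{prop: inequality}
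Suppose that $\nvol(o,X,\Delta)\geq\varepsilon$, and put $\fc_n=\gamma A+\fm_A^n$. There is $\lambda>0$, depending only on $d$, $r$, and $\varepsilon$, such that for all $m,n\geq1$ and all divisorial valuations $\nu$ centered on $\fm$,
\begin{equation}\label{eq: key}
a_\nu+\frac3m\,\nu(\gamma)\geq\frac1m\,\nu(\fb_m)+\lambda\,n^{-1+1/d}\,\nu(\fc_n).
\end{equation}
\end{proposition}

\begin{proof}
The ideal $\fc_n$ contains $\gamma$ and the $n$th powers of $d-1$ general linear forms. Hence $e(\fc_nR)\leq r\ord(\gamma)n^{d-1}$. By \eqref{eq: volume} and Proposition~\ref{prop: presentation}(3), we have $A_{(X,\Delta)}(\nu)\geq\lambda n^{-1+1/d}\nu(\fc_n)$ for a suitable $\lambda$. Now apply \eqref{eq: discrepancy} and Lemma~\ref{lem: approximation}.
\end{proof}

The last result of this section reduces a lower bound for the $F$-signature to the splitting of powers of $\gamma$.

\begin{lemma}\label{lem: signature}
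Suppose that for all $q\gg0$ there is an integer $j(q)$ with $\gamma^{j(q)}\notin I_e^{\Delta'}$, and that $j(q)/q\to\eta>0$. Then $s(R,\Delta')\geq(\eta/2)^d/d!$.
\end{lemma}

\begin{proof}
Let $y=(y_1,\ldots,y_d)$ be variables, and define $\Psi:A\to A[[y]]$ by $\Psi(x_j)=x_j+\gamma^2y_j$. Let $P^\Psi$ be obtained by applying $\Psi$ to the coefficients of $P$, and put $\delta=P'(z)$. Since $\gamma\in\delta B$, we have $P^\Psi(z+\delta w)=\delta^2Q(w)$, where $Q\in B[[y]][w]$ satisfies $Q(w)\equiv w$ modulo $(y,w^2)$. By Hensel's lemma, $Q$ has a root in $(y)B[[y]]$. So $\Psi$ extends to a homomorphism $B\to B[[y]]$ that is the identity modulo $(y)$.

The element $\Psi(\gamma)$ is a unit multiple of $\gamma$. Since $\gamma R\subseteq B$ and $R[[y]]$ is normal, $\Psi$ extends to $R\to R[[y]]$, and then to an automorphism of $R[[y]]$ fixing the $y_j$. This automorphism permutes the minimal primes of $\gamma$. It is the identity modulo $(y)$, so it fixes each of them. It therefore preserves $R(\lceil(q-1)\Delta'\rceil)[[y]]$. If $|\beta|<q$, the coefficient of $y^\beta$ in $\Psi$ is thus an $R^q$-linear endomorphism $\partial_\beta$ of $R(\lceil(q-1)\Delta'\rceil)$.

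Let $f\in A$ have order $\mu\leq j(q)/2$. Note that $j(q)<q$, because $\gamma\in\fm$. Choose a monomial $x^\beta$ of degree $\mu$ that occurs in $f$. Then $\partial_\beta(f)$ is a unit multiple of $\gamma^{2\mu}$, so it is not in $I_e^{\Delta'}$. Composing with $\partial_\beta$ shows that $f\notin I_e^{\Delta'}$. Therefore
\[
\ell(R/I_e^{\Delta'})\geq\ell\big(A/\fm_A^{\lfloor j(q)/2\rfloor+1}\big),
\]
and the lemma follows on dividing by $q^d$.
\end{proof}

\section{Limits in Characteristic Zero and Transfer of Valuations}\label{sec: limit}

In this section and the next, we fix a sequence of klt germs $(X_i,\Delta_i,o_i)$ of dimension $d$ over fields $k_i$ of characteristics $p_i\to\infty$. We assume that all have the same multiplicity $r<p_i$ and have normalized volume at least $\varepsilon$. We also fix $0\leq\Delta_i'\leq\Delta_i$ with nonzero coefficients at least $\varepsilon$. The objects of Section~\ref{sec: char p} attached to the $i$th germ carry the index $i$. Symbols without an index will now denote their limits.

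\subsection{The limit}

Fix a nonprincipal ultrafilter on the indices, and let ``almost all $i$'' refer to it. The ultraproduct $k$ of the $k_i$ is algebraically closed of characteristic $0$. If $T\subseteq k$ is a finitely generated $\ZZ$-algebra, then the inclusion is induced by homomorphisms $T\to k_i$ for almost all $i$. A nonzero element of $T$ has nonzero image for almost all $i$. Thus objects over $k$ have reductions over $k_i$, and a statement about general reductions holds for almost all $i$.

Taking ultraproducts of coefficients defines a surjective homomorphism
\[
\lim:\prod_iA_i\to A=k[[x_1,\ldots,x_d]].
\]
Put $P=\lim P_i$, $\gamma=\lim\gamma_i$, and $B=A[Z]/(P)$. The map $\lim$ extends to a surjection $\prod_iB_i\to B$. Let $\fb_m\subseteq B$ be the image of $\prod_i\fb_{m,i}$. These are ideals with $\fb_m\fb_{m'}\subseteq\fb_{m+m'}$ and $\gamma^m\in\fb_m$. Put $\fc_n=\gamma A+\fm_A^n$.

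The orders of the $\gamma_i$ are bounded, so $0\neq\gamma\in\fm_A$. Moreover, $\disc(P)$ divides $\gamma$. The ring $B$ is therefore reduced, though it need not be a domain. Let $\bar B$ be its quotient by one minimal prime, and let $S$ be the normalization of $\bar B$. Then $S$ is a complete normal local domain, finite over $A$, and $\gamma S\subseteq\bar B$. Valuations of $S$ are evaluated on $B$ through the map $B\to S$.

Log resolutions $Y\to\Spec(S)$ exist by \cite{Hironaka}. We use the differential forms on $Y$ constructed in \cite[Appendix~A]{dFEM11}, and we put $K_Y=\Div_Y(dx)\geq0$. For a prime divisor $E$ on $Y$ with valuation $\nu$, let $a_\nu=1+\ord_E(K_Y)$. If $E$ lies over the closed point, this agrees with the order of $dx$ defined by \eqref{eq: expansion}.

\subsection{Transfer of valuations}

Let $\nu$ be a divisorial valuation of $S$ centered on the maximal ideal, with residue field $\kappa$. Choose a uniformizer $t$ in the fraction field of $S$ and a coefficient field containing $k$. This gives an embedding $\iota:S\to\kappa[[t]]$ into the completed valuation ring. We write $\ini(f)\in\kappa$ for the leading coefficient of $\iota(f)$.

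The field $\kappa$ is the function field of a variety over $k$. Let $\kappa_i$ be the function fields of its reductions. Then $\kappa$ is a subfield of the ultraproduct of the $\kappa_i$, so limits of series in $\kappa_i[[t]]$ can be compared with series in $\kappa[[t]]$.

\begin{lemma}\label{lem: transfer}
For almost all $i$ there is an embedding $\iota_i:R_i\to\kappa_i[[t]]$ with the following properties.
\begin{enumerate}
\item The valuation $\nu_i=\ord_t\circ\,\iota_i$ is divisorial and centered on $\fm_i$, and its completed valuation ring is $\kappa_i[[t]]$.
\item For every sequence $f_i\in B_i$ with limit $f$, we have $\lim\iota_i(f_i)=\iota(f)$. Thus, if $\nu(f)<\infty$, then for almost all $i$ we have $\nu_i(f_i)=\nu(f)$, and $\ini(f_i)$ is the reduction of $\ini(f)$.
\item The expansions of $dx$ at the $\nu_i$ converge to its expansion at $\nu$. In particular, $a_{\nu_i}=a_\nu$ for almost all $i$.
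\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\xi_{j,i}\in t\kappa_i[[t]]$ with limit $\iota(x_j)$, and define $\iota_i$ on $A_i$ by $x_j\mapsto\xi_{j,i}$. Modulo any power of $t$, the image of a series depends on only finitely many of its coefficients. So (2) holds on the rings $A_i$.

Choose $\zeta_i^0\in\kappa_i[[t]]$ with limit $\iota(z)$, where $z$ is the class of $Z$. The values $P_i(\xi_i,\zeta_i^0)$ have limit $0$. The values $P_i'(\xi_i,\zeta_i^0)$ have the fixed finite order $\nu(P'(z))$ for almost all $i$. Newton's method therefore produces roots $\zeta_i$ of $P_i(\xi_i,Z)$ which also have limit $\iota(z)$. Setting $\iota_i(z_i)=\zeta_i$ gives local homomorphisms $B_i\to\kappa_i[[t]]$ that satisfy (2).

The rings $\bar B$ and $S$ have the same fraction field. So there are finitely many ratios of elements of $\bar B$, of value $0$, whose residues generate $\kappa$ over $k$, and there is one further ratio of value $1$. By (2), for almost all $i$ the valuation $\ord_t$ on the fraction field of $\iota_i(B_i)$ has residue field $\kappa_i$ and value group $\ZZ$. Abhyankar's inequality gives $\dim\iota_i(B_i)\geq d$. Since $B_i$ is a domain of dimension $d$, the map $\iota_i$ is injective. It extends to the normalization $R_i$, and (1) follows.

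Let $y_2,\ldots,y_d$ be a transcendence basis of $\kappa$ over $k$. For almost all $i$, its reduction is a separating transcendence basis of $\kappa_i$. The coefficient of $dx$ with respect to $\frac{dt}{t}\wedge dy_2\wedge\cdots\wedge dy_d$ is the determinant of the derivatives of the $\xi_{j,i}$ by $t\partial_t,\partial_{y_2},\ldots,\partial_{y_d}$. These derivations commute with limits, which proves (3).
\end{proof}

\begin{lemma}\label{lem: limit inequality}
Inequality \eqref{eq: key} holds for all $m,n\geq1$ and every prime divisor over $\Spec(S)$.
\end{lemma}

\begin{proof}
First let $\nu$ be centered on the maximal ideal. For almost all $i$, Lemma~\ref{lem: transfer} gives $a_{\nu_i}=a_\nu$, $\nu_i(\gamma_i)=\nu(\gamma)$, and $\nu_i(\fc_{n,i})=\nu(\fc_n)$. It also gives $\nu_i(\fb_{m,i})\geq\nu(\fb_m)$. Indeed, elements of the $\fb_{m,i}$ of smaller value would have a limit in $\fb_m$ of value less than $\nu(\fb_m)$. So \eqref{eq: key} for $\nu$ follows from Proposition~\ref{prop: inequality} for $\nu_i$.

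Now let $E'$ be any other prime divisor. Take a log resolution of $\fm_A$, $\fb_m$, $\fc_n$, and $\gamma$ on which $E'$ is a component of a simple normal crossing divisor containing all the relevant supports, including that of $K_Y$. By properness, $E'$ meets a component $E$ of the closed fiber. The monomial valuations with weights $(j,1)$ along $E'$ and $E$ are centered on the maximal ideal, and every term of \eqref{eq: key} is linear in the weights. Divide by $j$ and let $j\to\infty$.
\end{proof}

\subsection{The limit is klt}

Consider formal products of nonzero ideals with nonnegative rational exponents, and allow $\gamma$ to have any rational exponent. For such a product $\fa$, let $\cJ(\fa)$ be the set of $f$ in the fraction field of $S$ such that $\nu(f)+a_\nu>\nu(\fa)$ for every prime divisor over $\Spec(S)$. If $D$ is the divisor of $\fa$ on a log resolution $Y$, then
\[
\cJ(\fa)=H^0(Y,\cO_Y(K_Y-\lfloor D\rfloor)).
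\]
This is a finitely generated $S$-module. We will use relative Kawamata-Viehweg vanishing, proved in this generality in \cite{Murayama}: if $D$ has simple normal crossing support and $-D$ is nef over $S$, then $H^1(Y,\cO_Y(K_Y-\lfloor D\rfloor))=0$.

\begin{theorem}\label{thm: limit is klt}
For all sufficiently divisible $m$, we have $1\in\cJ(\fb_m^{1/m})$.
\end{theorem}

\begin{proof}
The modules $\cJ(\fb_m^{1/m})$ increase under divisibility of $m$. They lie in the finitely generated module $\cM_0$, where we put $\cM_u=\cJ(\gamma^{-1}\fm_A^u)$. So they have a largest member $\cJ_\infty$, which is attained for all sufficiently divisible $m$. We claim that
\begin{equation}\label{eq: claim}
1\in\cJ_\infty+\cM_u\qquad\text{for every integer }u\geq1.
\end{equation}
The submodules $\cM_u$ decrease and have intersection $0$. Since $S$ is complete, Chevalley's lemma shows that each $\fm_A^j\cM_0$ contains some $\cM_u$. So \eqref{eq: claim} and Krull's intersection theorem will give $1\in\cJ_\infty$.

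Fix $u$. Choose $n$ with $\lambda n^{1/d}\geq2u$, put $s=u/n$, and choose $m\geq4$ with $4/m\leq s$. By Lemma~\ref{lem: limit inequality},
\begin{equation}\label{eq: membership}
1\in\cJ\big(\fb_m^{1/m}\,\gamma^{-4/m}\,\fc_n^{2s}\big).
\end{equation}
Indeed, the required inequality is strict when $\nu(\gamma)>0$ because $4/m>3/m$. When $\nu(\gamma)=0$, we have $\nu(\fb_m)=\nu(\fc_n)=0<a_\nu$.

On a log resolution $Y$, let $G$, $\Gamma$, $M$, and $F$ be the divisors of $\fb_m$, $\gamma$, $\fm_A$, and $\fc_n$. Then $\Gamma=F+G_1$ and $nM=F+G_2$, where $G_1$ and $G_2$ are effective and disjoint. Put $D=\frac1mG-\frac4m\Gamma+2sF$, and write $\mathcal{F}(D')=\cO_Y(K_Y-\lfloor D'\rfloor)$. Disjointness gives an exact sequence
\[
0\to\mathcal{F}(D+sG_1+sG_2)\to\mathcal{F}(D+sG_1)\oplus\mathcal{F}(D+sG_2)\to\mathcal{F}(D)\to0.
\]
The negative of
\[
D+sG_1+sG_2=\tfrac1mG+\big(s-\tfrac4m\big)\Gamma+uM
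\]
is nef over $S$. So the first sheaf has no $H^1$, and the sequence is exact on global sections. Finally, $D+sG_1\geq\frac1mG$ and $D+sG_2\geq-\Gamma+uM$. Hence the sections of the two middle summands lie in $\cJ_\infty$ and $\cM_u$, respectively. Now \eqref{eq: claim} follows from \eqref{eq: membership}.
\end{proof}

\section{Frobenius Splittings and Lower Bounds for the $F$-signature}

We keep the sequence and the notation of Section~\ref{sec: limit}.

\begin{theorem}\label{thm: splitting}
There exist $\eta>0$ and an integer $j_0$ such that, for almost all $i$ and all sufficiently large powers $q=p_i^e$,
\[
\gamma_i^{\lfloor\eta q\rfloor-j_0}\notin I_e^{\Delta_i'}.
\]
\end{theorem}

\begin{proof}
\emph{Step 1: choice of a divisor.} By Theorem~\ref{thm: limit is klt}, we can fix $m\geq2$ with $1\in\cJ(\fb_m^{1/m})$. Let $Y$ be a projective log resolution on which $\fb_m$, $\gamma$, and $\fm_A$ have divisors $G$, $\Gamma$, and $M$. We may assume that $Y$ carries an effective divisor $H_0$ with $-H_0$ ample, and that the union of the supports of $K_Y$, $G$, $\Gamma$, $M$, and $H_0$ has simple normal crossings. For a small rational $\eta>0$, all coefficients of
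\[
\Lambda=\tfrac1mG+\eta\Gamma-K_Y
\]
are less than $1$.

Let $H=H_0+\Gamma+nM$, so that $-H$ is ample. If $n\gg0$, the maximum of $\ord_E(H)/(1-\ord_E\Lambda)$ over prime divisors $E$ of $Y$ is attained at a component $E$ of $M$. Adding a small rational multiple of $E$ to $H$ makes $E$ the only maximizer and keeps $-H$ ample. Now replace $H$ by a large and divisible multiple. Then $H$ is integral, $H\geq\Gamma$, the divisor $-H|_E$ is very ample, and the restriction
\[
H^0(Y,\cO_Y(-H))\to H^0(E,\cO_E(-H))
\]
is surjective. There is a rational $\tau>0$ such that $\Lambda+\tau H$ has coefficient $1$ along $E$ and coefficients less than $1$ elsewhere.

The divisor $E$ is a smooth projective variety over $k$. Put $\nu=\ord_E$, $a=a_\nu$, and $b=\ord_E(H)$, and choose $t$ and $\iota$ as in Lemma~\ref{lem: transfer}.

\emph{Step 2: initial forms.} For a $\QQ$-divisor $D'$ on $Y$, put
\[
D'_E=\big(D'-\ord_E(D')\Div(t)\big)\big|_E.
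\]
Then $\Div(\ini f)=\Div(f)_E$. The leading coefficient $\theta$ of $dx$ in \eqref{eq: expansion} is the residue of $t^{-a}dx$ along $E$. By adjunction, $\Div(\theta)=(K_Y+E)_E$.

Let $g$ be a general $k$-linear combination of generators of $\fb_m$. Then $\nu(g)=\ord_E(G)$ and $\Div(\ini g)=G_E+Q$, where $Q$ is a general member of a base point free linear system on $E$. The coefficient of $E$ in $\Lambda+\tau H$ is $1$, so
\begin{equation}\label{eq: weight}
\tfrac1m\nu(g)+\eta\,\nu(\gamma)+\tau b=a.
\end{equation}
Define
\[
D=-\big(\tfrac1m\Div(\ini g)+\eta\Div(\ini\gamma)+\tau H_E\big).
\]
This divisor is $\QQ$-linearly equivalent to $-\tau H|_E$, and hence is ample. Moreover,
\[
-D-\Div(\theta)=\tfrac1mQ+(\Lambda+\tau H-E)|_E.
\]
By Bertini's theorem, the right side has simple normal crossing support and coefficients less than $1$. So $D$ and $\theta$ satisfy the hypotheses of Lemma~\ref{lem: Hara}.

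Since $H\geq\Gamma$, we have $H^0(Y,\cO_Y(-H))\subseteq\gamma S\subseteq\bar B$. Choose $h_1,\ldots,h_w\in B$, all of value $b$, whose initial forms are a basis of $\{f\in\kappa\mid\Div(f)\geq H_E\}$.

\emph{Step 3: exponents.} For an integer $j_0$ and a large integer $q$, put
\[
j_1=\lceil q/m\rceil,\qquad j_2=\lfloor\eta q\rfloor-j_0,\qquad j_3=\lfloor\tau q\rfloor,
\]
\[
\rho=(q-1)a-j_1\nu(g)-j_2\nu(\gamma)-j_3b.
\]
By \eqref{eq: weight}, the difference $\rho-j_0\nu(\gamma)$ is bounded independently of $q$ and $j_0$. We have $\nu(\gamma)>0$. The values of $\nu$ on $\bar B$ form a semigroup that generates $\ZZ$, so they include all large integers. We can therefore fix $j_0$ so that $\rho$ takes only finitely many values, each of which is the value of some $f_\rho\in B$. Put
\[
\Sigma_q=\Div(\theta)+j_1\Div(\ini g)+j_2\Div(\ini\gamma)+\Div(\ini f_\rho)+j_3H_E.
\]
The divisors $\Sigma_q+qD$ have bounded coefficients and are supported on a fixed divisor. Choose an effective divisor $\Sigma$ with $\Sigma\geq\Sigma_q+qD$ for all $q$.

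\emph{Step 4: return to characteristic $p_i$.} Choose $g_i\in\fb_{m,i}$ and $h_{j,i},f_{\rho,i}\in B_i$ with limits $g$, $h_j$, and $f_\rho$. We use the same symbols for objects on $E$ and for their reductions. For almost all $i$, the following statements hold.
\begin{itemize}
\item The valuation $\nu_i$ of Lemma~\ref{lem: transfer} is defined. The values and leading coefficients of the chosen elements, of $\gamma_i$, and of $dx$ are the reductions of those at $\nu$.
\item For $j\gg0$, the forms of degree $j$ in the $\ini(h_{1,i}),\ldots,\ini(h_{w,i})$ span the space $\{f\in\kappa_i\mid\Div(f)\geq jH_E\}$. This holds because $-H|_E$ is very ample.
\item The conclusion of Lemma~\ref{lem: Hara} holds for $D$, $\theta$, and $\Sigma$.
\end{itemize}
Fix such an $i$, and let $q=p_i^e\gg0$. There is a form $\psi$ with $C^e(\psi)=\theta$ and $\Div(\psi)\geq\Sigma-qD\geq\Sigma_q$. Hence there is a homogeneous polynomial $\Pi$ over $k_i$ of degree $j_3$ such that
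\[
\psi=\ini(g_i)^{j_1}\ini(\gamma_i)^{j_2}\ini(f_{\rho,i})\,\Pi\big(\ini(h_{1,i}),\ldots,\ini(h_{w,i})\big)\,\theta.
\]
Put $u=g_i^{j_1}f_{\rho,i}\,\Pi(h_{1,i},\ldots,h_{w,i})$. By the definition of $\rho$,
\[
u\gamma_i^{j_2}\,dx=t^{qa}\,\frac{dt}{t}\wedge\psi+\text{terms of higher order in }t.
\]
By \eqref{eq: Cartier}, the form $C^e(u\gamma_i^{j_2}dx)$ has leading term $t^a\frac{dt}{t}\wedge\theta$. This is also the leading term of $dx$, so
\[
\nu_i\big(\Phi^e(u\gamma_i^{j_2})\big)=0.
\]
On the other hand, $u\in\fb_{mj_1,i}\subseteq\fb_{q-1,i}$. By \eqref{eq: maps}, the map $f\mapsto\Phi^e(uf)$ sends $R_i(\lceil(q-1)\Delta_i'\rceil)$ into $R_i$. Its value at $\gamma_i^{j_2}$ is an element of $R_i$ of value $0$ for a valuation centered on $\fm_i$, and so is a unit.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main: F-regular}]
By Theorem~\ref{thm: multiplicity}, the multiplicity is bounded in terms of $d$ and $N$, and in terms of $d$ alone for complete intersections. If no $p_0$ and $c$ exist, then there is a sequence of germs satisfying the hypotheses with $p_i\to\infty$ and $s(R_i,\Delta_i')\to0$. After passing to a subsequence, all of them have the same multiplicity $r<p_i$. Theorem~\ref{thm: splitting} and Lemma~\ref{lem: signature} then give
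\[
s(R_i,\Delta_i')\geq\frac{1}{d!}\Big(\frac{\eta}{2}\Big)^d
\]
for infinitely many $i$, a contradiction. Strong $F$-regularity follows from positivity of the $F$-signature.
\end{proof}

\section{Consequences and Examples}

\begin{proof}[Proof of Main Theorem~\ref{main: characterization}]
Sufficiency is Main Theorem~\ref{main: F-regular}. For necessity, let $(R,\Delta)$ be strongly $F$-regular. By \cite[Main Theorem~4]{LP26},
\[
e(R)\leq d!/s(R)^{d-1}\leq d!/s(R,\Delta)^{d-1}.
\]
It remains to see that $\nvol(o,X,\Delta)\geq d!\,s(R,\Delta)$. This inequality is known (see \cite{LLX20}), and we recall the argument. Let $\nu$ be a divisorial valuation centered on $\fm$, let $a=a_\nu(\omega)$, and let $u$ satisfy \eqref{eq: maps} for $\Delta$. By \eqref{eq: discrepancy}, $\nu(u)\geq(q-1)(a-A_{(X,\Delta)}(\nu))$. If $\nu(f)>(q-1)A_{(X,\Delta)}(\nu)$, then \eqref{eq: image} gives $\nu(\Phi^e_\omega(uf))>0$. So every such $f\in R$ lies in $I_e^\Delta$. Comparing colengths gives $d!\,s(R,\Delta)\leq A_{(X,\Delta)}(\nu)^d\vol(\nu)$.
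\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main: consequences}]
Strongly $F$-regular rings are Cohen-Macaulay. The two groups in (1) have order at most $1/s(R)$ by \cite{CRST18} and \cite{Martin22}. Part (2) follows from the containment $I^{(d\lceil h/s(R)\rceil n)}\subseteq I^n$ of \cite[Main Theorem~4]{LP26}, in which $h\leq d$ is the largest height of an associated prime of $I$.

In (3), the upper bound is \cite{HW02}. Put $t_0=\lct_{(X,\Delta)}(f)\leq1$. We may assume that $t_0>\eta$. Choose a rational number $t$ with $\max\{t_0-\eta,\eta/4\}\leq t\leq t_0-\eta/2$, and let $\Delta_t=\Delta+t\Div(f)$. Then
\[
A_{(X,\Delta_t)}\geq(1-t/t_0)A_{(X,\Delta)}\geq\tfrac\eta2A_{(X,\Delta)}.
\]
So $(X,\Delta_t,o)$ is klt, with normalized volume at least $(\eta/2)^d\varepsilon$ and nonzero coefficients at least $\min\{\varepsilon,\eta/4\}$. By Main Theorem~\ref{main: F-regular}, it is strongly $F$-regular once $p$ is large in terms of $d$, $N$, $\varepsilon$, and $\eta$. Thus $\fpt_{(R,\Delta)}(f)\geq t$.
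\end{proof}

We close with two examples of well-known types. They show that the volume and the coefficients must be controlled.

\begin{example}\label{ex: volume}
Let $p\geq5$ with $p\equiv2\pmod3$, let $n=p+1$, and let $X$ be the hypersurface $x^3+y^3+z^3+w^n=0$. The singularity is isolated and weighted homogeneous. The blowup with weights $(n,n,n,3)$ is toroidal, and its exceptional valuation has log discrepancy $3$ when normalized by these weights. So $X$ is klt and Gorenstein, hence canonical, and it has multiplicity $3$. Since $3\nmid p-1$, we have $(x^3+y^3+z^3)^{p-1}\in(x^p,y^p,z^p)$. Also $w^n\in(w^p)$. By Fedder's criterion, $X$ is not $F$-pure. The same valuation shows that the normalized volume is at most $27/n^2$.
\end{example}

\begin{example}\label{ex: coefficients}
Let $p\geq5$, let $f=x^p+y^{p+1}$ on $\mathbb{A}^2$, and let $\Delta=\frac{3}{2p}\Div(f)$. A toric resolution gives $\lct(f)=\frac1p+\frac1{p+1}$, so $A_{(\mathbb{A}^2,\Delta)}\geq\frac1{10}A_{\mathbb{A}^2}$. These pairs are therefore klt, with normalized volumes bounded away from $0$. However, $f\in(x^p,y^p)$ implies $\fpt(f)\leq1/p$, so none of them is $F$-pure.
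\end{example}

\begin{thebibliography}{dFEM11}

\bibitem[AA26]{AA26} R.~Ajit and D.~Apsley, \emph{Uniform positivity of the $F$-signature and pure descent of klt singularities}, arXiv:2611.26163.

\bibitem[BST12]{BST12} M.~Blickle, K.~Schwede, and K.~Tucker, \emph{$F$-signature of pairs and the asymptotic behavior of Frobenius splittings}, Adv. Math. \textbf{231} (2012), 3232--3258.

\bibitem[CRST18]{CRST18} J.~Carvajal-Rojas, K.~Schwede, and K.~Tucker, \emph{Fundamental groups of $F$-regular singularities via $F$-signature}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018), 993--1016.

\bibitem[CTW18]{CTW18} P.~Cascini, H.~Tanaka, and J.~Witaszek, \emph{Klt del Pezzo surfaces which are not globally $F$-split}, Int. Math. Res. Not. (2018), 2135--2155.

\bibitem[dFEM11]{dFEM11} T.~de~Fernex, L.~Ein, and M.~Musta\c{t}\u{a}, \emph{Log canonical thresholds on varieties with bounded singularities}, Classification of algebraic varieties, Eur. Math. Soc., 2011, 221--257.

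\bibitem[dFM09]{dFM09} T.~de~Fernex and M.~Musta\c{t}\u{a}, \emph{Limits of log canonical thresholds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 491--515.

\bibitem[HaW19]{HW19} C.~Hacon and J.~Witaszek, \emph{On the rationality of Kawamata log terminal singularities in positive characteristic}, Algebr. Geom. \textbf{6} (2019), 516--529.

\bibitem[Har98a]{Hara98} N.~Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. \textbf{120} (1998), 981--996.

\bibitem[Har98b]{Hara98b} N.~Hara, \emph{Classification of two-dimensional $F$-regular and $F$-pure singularities}, Adv. Math. \textbf{133} (1998), 33--53.

\bibitem[HW02]{HW02} N.~Hara and K.-i.~Watanabe, \emph{$F$-regular and $F$-pure rings vs.\ log terminal and log canonical singularities}, J. Algebraic Geom. \textbf{11} (2002), 363--392.

\bibitem[Hir64]{Hironaka} H.~Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. \textbf{79} (1964), 109--326.

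\bibitem[HH90]{HH90} M.~Hochster and C.~Huneke, \emph{Tight closure, invariant theory, and the Brian\c{c}on-Skoda theorem}, J. Amer. Math. Soc. \textbf{3} (1990), 31--116.

\bibitem[HuW15]{HuW15} C.~Huneke and K.-i.~Watanabe, \emph{Upper bound of multiplicity of $F$-pure rings}, Proc. Amer. Math. Soc. \textbf{143} (2015), 5021--5026.

\bibitem[Jia26]{Jiang26} X.~Jiang, \emph{Boundedness and Kawamata-Viehweg vanishing for threefolds of Fano type in large characteristics}, arXiv:2611.32354.

\bibitem[Li18]{Li18} C.~Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. \textbf{289} (2018), 491--513.

\bibitem[LLX20]{LLX20} C.~Li, Y.~Liu, and C.~Xu, \emph{A guided tour to normalized volume}, Geometric analysis, Progr. Math. \textbf{333}, Birkh\"auser, 2020, 167--219.

\bibitem[LiP26]{LiuPande} Y.~Liu and S.~Pande, \emph{On positivity of the limit $F$-signature}, arXiv:2605.16636.

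\bibitem[LuP26]{LP26} H.~Luo and T.~Polstra, \emph{Uniform positivity of $F$-signature and effective ideal containments}, arXiv:2611.25974.

\bibitem[Mar22]{Martin22} I.~Martin, \emph{The number of torsion divisors in a strongly $F$-regular ring is bounded by the reciprocal of $F$-signature}, Comm. Algebra \textbf{50} (2022), 1595--1605.

\bibitem[MS97]{MS97} V.~B.~Mehta and V.~Srinivas, \emph{A characterization of rational singularities}, Asian J. Math. \textbf{1} (1997), 249--271.

\bibitem[Mur25]{Murayama} T.~Murayama, \emph{Relative vanishing theorems for $\mathbf{Q}$-schemes}, Algebr. Geom. \textbf{12} (2025), 84--144.

\bibitem[Mus02]{Mustata02} M.~Musta\c{t}\u{a}, \emph{The multiplier ideals of a sum of ideals}, Trans. Amer. Math. Soc. \textbf{354} (2002), 205--217.

\bibitem[Sat21]{Sato21} K.~Sato, \emph{Ascending chain condition for $F$-pure thresholds with fixed embedding dimension}, Int. Math. Res. Not. (2021), 7205--7223.

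\bibitem[Tak04]{Takagi04} S.~Takagi, \emph{An interpretation of multiplier ideals via tight closure}, J. Algebraic Geom. \textbf{13} (2004), 393--415.

\bibitem[XZ24]{XZ24} C.~Xu and Z.~Zhuang, \emph{Boundedness of log Fano cone singularities and discreteness of local volumes}, arXiv:2404.17134.

\bibitem[Zhu24]{Zhuang24} Z.~Zhuang, \emph{On boundedness of singularities and minimal log discrepancies of Koll\'ar components}, J. Algebraic Geom. \textbf{33} (2024), 521--565.

\end{thebibliography}

\end{document}
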